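\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\Hod}{\mathcal M_{\mathrm{Hod}}}
\newcommand{\eps}{\epsilon}
\newcommand{\ti}[1]{\textit{#1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Real opers and Strebel differentials in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The spectrum of the quantum Hitchin system on a closed Riemann surface is expected to consist of the opers with real monodromy. For $SL(2)$ these are classified by grafting, and approximated by Strebel differentials with integral heights. We describe them for $SL(K)$, for every $K$. They are transverse intersection points, and they deform uniquely over all of Teichm\"uller space. Away from the discriminant, they are asymptotically in 1-1 correspondence with the spectral curves whose periods have imaginary parts in $\pi\Z$. The spectral network of such a curve lies on a finite graph, as for a Strebel differential. The set of all real opers obeys a Weyl law. We also prove that real opers are discrete for every semisimple group, as expected by Etingof, Frenkel and Kazhdan.
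\end{abstract}

\tableofcontents

\section{Introduction}

Hollands and Neitzke \cite{HN} identified the complexified Fenchel-Nielsen coordinates as the spectral coordinates attached to a Strebel differential. They asked what becomes of this picture for $SL(K)$, and suggested looking for the answer on a real locus of the Coulomb branch. Their aim was to extend \cite{NRS,T11}, where Fenchel-Nielsen coordinates are used to describe the variety of opers and to quantize the Hitchin system. For single-valued wave functions the quantization condition can be stated without coordinates \cite{T17,EFK1,EFK2}: the spectrum should consist of the \ti{real opers}, those whose monodromy is isomorphic to its complex conjugate.

The main result of this paper is that in every rank the real opers, up to a set of density zero, are in 1-1 correspondence with a lattice of points on that real locus.

\medskip

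To state this precisely we need some notation. Fix $K\ge2$ and a closed Riemann surface $C$ of genus $g\ge2$, with canonical bundle $\omega$. The Coulomb branch, or Hitchin base, is
\begin{equation}
\cB=\bigoplus_{j=2}^K H^0(C,\omega^j),\qquad d=\dim_\R\cB=(K^2-1)(2g-2).
\end{equation}
We write its points as $u=(\varphi_2,\dots,\varphi_K)$ and rescale them by $R\cdot u=(R^j\varphi_j)_j$. Each $u$ labels an $SL(K)$-oper, with monodromy $\rho_u$, and we call $u$ \ti{real} if $\bar\rho_u\simeq\rho_u$. It also labels a spectral curve
\begin{equation}
\Sigma_u=\{\chi_u(\lambda)=0\}\subset T^*C,\qquad \chi_u(\lambda)=\lambda^K+\sum_j\varphi_j\lambda^{K-j}.
\end{equation}
Let $\cB^\circ\subset\cB$ be the dense Zariski open set where the discriminant of $\chi_u$ has only simple zeroes. Call $u\in\cB^\circ$ an \ti{integral Strebel point} if
\begin{equation}\label{eq:strebel}
\im\oint_\gamma\lambda\in\pi\Z\qquad\text{for all }\gamma\in H_1(\Sigma_u,\Z).
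\end{equation}
The imaginary parts of the periods give local affine coordinates on $\cB^\circ$, in which these points form a lattice. Let $\nu$ be the Lebesgue measure for which this lattice has covolume $1$, extended by zero to $\cB$. Distances in $\cB^\circ$ refer to the special K\"ahler metric. All this is reviewed in \S\ref{sec:setup}.

We will prove the following five statements.

\begin{itemize}
\item[(A)] \ti{If $\rho_{u'}\simeq\bar\rho_u$, then $u'=u$, and $\rho_u$ is conjugate into $SL(K,\R)$. At such a point the variety of opers meets its complex conjugate transversely.}

\item[(B)] \ti{As the complex structure of $C$ varies, the real opers form a covering space of Teichm\"uller space.}

\item[(C)] \ti{Let $\mathcal C$ be the cone over a compact subset of $\cB^\circ$, and let $\eps>0$ be sufficiently small. Outside a bounded set, each integral Strebel point in $\mathcal C$ has exactly one real oper within distance $\eps$, and each real oper in $\mathcal C$ has exactly one integral Strebel point within distance $\eps$.}

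\item[(D)] \ti{The measure $\nu$ is locally finite on $\cB$, and for every compactly supported continuous function $\phi$ on $\cB$,}
\begin{equation}\label{eq:weyl}
\lim_{R\to\infty}R^{-d}\sum_{u\ \mathrm{real}}\phi(R^{-1}\cdot u)=\int\phi\,d\nu.
\end{equation}

\item[(E)] \ti{For every connected complex semisimple group $G$, the real $G$-opers on $C$ form a closed discrete set.}
\end{itemize}
In (E), complex conjugation is taken with respect to the split form of $G$.

\medskip

In \S\ref{sec:real} we prove (A). The point is that a deformation of a scalar differential equation is represented by a matrix of rank one, which makes a certain Hermitian form positive. In \S\ref{sec:wkb} we use rough WKB estimates, valid for arbitrarily singular spectral curves, to prove (E). Combining these two sections with a maximum principle gives (B) in \S\ref{sec:teich}.

In \S\ref{sec:conj} we abelianize complex conjugation: we show that in the semiclassical limit it twists the spectral line bundle by an explicit flat line bundle. This gives (C) in \S\ref{sec:count}. To get (D) we must also show that real opers do not accumulate near the discriminant, and for that we use a quantitative form of (A).

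\subsection*{Rank two and beyond}

For $K=2$ the real opers are the real projective structures, and they are well understood. Faltings \cite{Fa} proved transversality. Goldman \cite{Go} classified them by grafting along multicurves, and Tanigawa \cite{Ta} showed that integral grafting is a homeomorphism of Teichm\"uller space. Dumas \cite{Du} showed that their Schwarzian derivatives are approximated by Strebel differentials. Baba \cite{Ba} studied the intersections of the varieties of opers for two different complex structures.

Grafting has no known replacement for $K>2$. Etingof, Frenkel and Kazhdan \cite{EFK1,EFK2} expect real opers to be discrete, with monodromy in the split form. That reality is an exact version of a Bohr-Sommerfeld condition such as \eqref{eq:strebel} is expected on physical grounds; see \cite{T17,GW}. We are not aware of earlier proofs of (A)--(D) for $K>2$, or of (E) in general. Particular higher rank networks of Fenchel-Nielsen type were studied in \cite{HK,HN3}; see also \cite{KT}.

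We do not construct higher rank Fenchel-Nielsen coordinates here. Instead we treat the quantization problem directly. Some consequences, and the questions we leave open, are in \S\ref{sec:cons}.

\section{Opers and spectral curves}\label{sec:setup}

In this section we fix conventions, and explain why the points \eqref{eq:strebel} deserve their name.

\subsection{Opers}

Fix a square root of $\omega$. An \ti{oper} is a holomorphic differential operator $\omega^{(1-K)/2}\to\omega^{(1+K)/2}$ which locally equals $\partial^K$ plus terms of order at most $K-2$. Choose a projective structure on $C$; unless we say otherwise it is the uniformizing one. In projective coordinates, every oper has the form \cite{DIZ}
\begin{equation}\label{eq:oper}
L_u=\partial^K+\sum_{j=2}^K\sum_{l=0}^{K-j}c_{jl}\,\varphi_j^{(l)}\,\partial^{K-j-l}
\end{equation}
for a unique $u\in\cB$. The $c_{jl}$ are universal constants, and we only need to know that $c_{j0}=1$ and $c_{j1}=(K-j)/2$.

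The solutions of $L_uy=0$ on the universal cover form a vector space $V_u$, on which $\pi_1(C)$ acts by $\rho_u$. We use the basis $y_1,\dots,y_K$ whose Wronskian matrix at a fixed basepoint is the identity. Then $\rho_u$ takes values in $SL(K)$ and is entire in $u$.

The representation $\rho_u$ is irreducible. Indeed, the Wronskian of an invariant subspace of dimension $0<k<K$ would be a nonzero holomorphic section of a flat twist of $\omega^{-k(K-k)/2}$, which has negative degree. Thus $\rho_u$ is a smooth point of the character variety $\cM$, which has complex dimension $d$.

Choose linear coordinates $x_i$ on $\cB$, with $x_i$ of weight $j_i$ under rescaling, and let $N$ be a common multiple of the weights. We put
\begin{equation}\label{eq:F}
F(u,u')=\sum_i\big(x_i(u)\,\overline{x_i(u')}\big)^{N/j_i},\qquad \|u\|=F(u,u)^{1/2N}.
\end{equation}
Then $F$ is holomorphic on $\cB\times\bar\cB$, and $\|R\cdot u\|=R\|u\|$.

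\subsection{Integral Strebel points}\label{ssec:strebel}

For $u\in\cB^\circ$ the curve $\Sigma=\Sigma_u$ is smooth and connected, and exactly two sheets meet over each branch point. Let $\Lambda$ be the kernel of the pushforward $H^1(\Sigma,\Z)\to H^1(C,\Z)$. It has rank $d$. Since $\lambda$ has trace zero, $\im[\lambda]$ lies in $\Lambda_\R$.

A variation $\dot u$ changes $[\lambda]$ by the class of
\begin{equation}\label{eq:lambdadot}
\dot\lambda=-\frac{\sum_j\dot\varphi_j\lambda^{K-j}}{\partial_\lambda\chi_u}.
\end{equation}
This formula identifies $\cB$ with the holomorphic $1$-forms of trace zero on $\Sigma$. Hence $u\mapsto\pi^{-1}\im[\lambda]$ is a local diffeomorphism to $\Lambda_\R$, homogeneous of degree $1$. The integral Strebel points are the preimages of $\Lambda$, and $\nu$ is the pullback of the Lebesgue measure normalized by $\Lambda$. The special K\"ahler norm of $\dot u$ is the $L^2$ norm of $\dot\lambda$.

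At an integral Strebel point the cycles with real period form a sublattice of corank at most one, which contains a Lagrangian sublattice. So there is an electromagnetic frame in which all the electric periods $a^I$ are real. This is the kind of real locus considered in \cite{HN}.

Moreover, $\Theta=\im\int\lambda$ is a well defined map $\Sigma\to\R/\pi\Z$. Consider the spectral network at phase zero \cite{GMN}. Along a wall of type $ij$ the form $\lambda_i-\lambda_j$ is real, so $\Theta_i-\Theta_j$ is constant. Such a wall is born either at a branch point, or at a crossing of walls of types $ik$ and $kj$. By induction the constant is always zero. Since $\lambda_i-\lambda_j$ has only isolated zeroes, it follows that \ti{the whole network lies on the finite graph where $\Theta_i=\Theta_j$ for some $i\ne j$.}

For $K=2$ the existence of $\Theta$ shows that all horizontal leaves of $\lambda^2$ are compact. So $\lambda^2$ is a Strebel differential, and the graph is a Fenchel-Nielsen or contracted Fenchel-Nielsen network in the sense of \cite{HN}.

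\subsection{Semiclassical families}\label{ssec:families}

Let $\hbar_n\to0$ be positive numbers. Let $C_n\to C$ be complex structures on a fixed surface, described by convergent holomorphic coordinates on a fixed finite open cover. By a \ti{semiclassical family} we mean a sequence of holomorphic systems
\begin{equation}\label{eq:system}
\hbar_n\,\partial\psi=A_n\psi
\end{equation}
on the sets of this cover, glued by holomorphic transition matrices. We require that the $A_n$, the transition matrices and their inverses all converge locally uniformly. The limit is then a Higgs bundle on $C$, with Higgs field $\lim A_n\,dz$.

The basic example is the sequence of opers $R_n\cdot u_n$, with $u_n\to u$ and $\hbar_n=1/R_n$. Here we take
\begin{equation}\label{eq:jet}
\psi=(y,\hbar\,\partial y,\dots,\hbar^{K-1}\partial^{K-1}y).
\end{equation}
The coefficient and transition matrices are polynomial in $(u,\hbar)$. At $\hbar=0$ the coefficient is the companion matrix of $\chi_u$, so the limit is the point of the Hitchin section over $u$.

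\section{Real structures on opers}\label{sec:real}

In this section we prove (A), together with some estimates needed for (D).

Throughout, $R\ge2$ and $\|u\|,\|u'\|\le R$. We write $a\lesssim b$ to mean $a\le e^{cR}b$, with $c$ independent of $u$, $u'$ and $R$. We fix a standard set of $2g$ generators $\gamma$ of $\pi_1(C)$.

\subsection{Preliminary estimates}

The transposed operator $L_u^t$ acts between the same line bundles as $L_u$. Lagrange's identity
\begin{equation}\label{eq:lagrange}
(L_uy)\,\eta-y\,(L^t_u\eta)=\partial[y,\eta]
\end{equation}
defines a coordinate-independent bidifferential expression $[y,\eta]$. It pairs $V_u$ perfectly with the solutions of $L_u^t$. Let $\eta_1,\dots,\eta_K$ be the basis dual to the $y_i$; its Wronskian is $\pm1$.

Apply Gronwall's inequality to \eqref{eq:system} with $\hbar=1/R$. On any fixed compact subset of the universal cover, it shows that the Wronskian matrices of the $y_i$ and the $\eta_i$ are $\lesssim1$. So are their inverses and their derivatives of any fixed order. Likewise $\|\rho_u(\gamma)^{\pm1}\|\lesssim1$.

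For sections $s$ of a fixed smooth line bundle on $C$ there is an interpolation inequality $\|s\|_{C^{2K}}\le c\,\|s\|_{L^2}^\theta\|s\|_{C^{2K+1}}^{1-\theta}$, with $\theta>0$. We use it in the form
\begin{equation}\label{eq:interp}
\|s\|_{C^{2K+1}}\lesssim a\lesssim\|s\|_{C^{2K}}\quad\Longrightarrow\quad a\lesssim\|s\|_{L^2}.
\end{equation}

\subsection{Toda fields}\label{ssec:toda}

Suppose $J:V_u\to V_{u'}$ is a nonzero antilinear map commuting with $\pi_1(C)$. We first show that \ti{$J$ is invertible, and}
\begin{equation}\label{eq:cond}
\|J\|\,\|J^{-1}\|\lesssim1.
\end{equation}

The expression
\begin{equation}
\Phi=\sum_i\eta_i\,\overline{Jy_i}
\end{equation}
is independent of the basis, so it descends to a section of $|\omega|^{1-K}$ over $C$. (For real opers this is the section which appears as a Hecke eigenvalue in \cite{EFK2}.) Put $\Phi_0=1$ and $\Phi_k=\det(\partial^i\bar\partial^j\Phi)_{0\le i,j<k}$. By the Cauchy-Binet formula $\Phi_k$ is a sum of products of Wronskians. So it is a section of $|\omega|^{-k(K-k)}$, and $|\Phi_K|=|\det J|$. Jacobi's determinant identity gives the classical Toda equations
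\begin{equation}
\Phi_k\,\partial\bar\partial\Phi_k-\partial\Phi_k\,\bar\partial\Phi_k=\Phi_{k-1}\Phi_{k+1}.
\end{equation}

Let $\varrho|dz|$ be the hyperbolic metric, so that $\partial\bar\partial\log\varrho=\varrho^2/4$. Let $M_k$ be the maximum of the function $|\Phi_k|\varrho^{k(K-k)}$ on $C$. If $M_k>0$, then at a maximum point
\begin{equation}
0\ge\re\frac{\Phi_{k-1}\Phi_{k+1}}{\Phi_k^2}+\frac{k(K-k)}4\varrho^2.
\end{equation}
Hence $M_{k-1}M_{k+1}\ge M_k^2/4$ for $0<k<K$. Since $M_0=1$, this gives
\begin{equation}
|\det J|=M_K\ge4^{-K(K-1)/2}M_1^K.
\end{equation}
The matrix $(\partial^i\bar\partial^j\Phi)_{i,j<K}$ recovers $J$ after multiplication by inverse Wronskian matrices. So \eqref{eq:interp} gives $\|J\|\lesssim M_1$. Thus $\|J\|^K\lesssim|\det J|$, which implies \eqref{eq:cond}.

\subsection{A positive Hermitian form}\label{ssec:positive}

The next computation extends the one made by Faltings \cite{Fa} for $K=2$.

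Let $P:\omega^{(1-K)/2}\to\omega^{(1+K)/2}$ be a holomorphic differential operator of order at most $K-2$. Such operators form a finite-dimensional space, the tangent space to the opers, and we fix a norm $|P|$ on it. Define an equivariant holomorphic $1$-form with values in $\Hom(V_{u'},V_u)$ by
\begin{equation}
\alpha_P(y)=\sum_i\big((Py)\,\eta_i\,dz\big)\otimes y_i,\qquad y\in V_{u'}.
\end{equation}
At a point $z$ this map has rank at most one. It is $y\mapsto(Py)(z)\,\eta(z)\,dz$, where
\begin{equation}
\eta(z)=\sum_i\eta_i(z)\,y_i\in V_u.
\end{equation}

On $\Hom(V_{u'},V_u)$ there is an invariant sesquilinear form $(X,Y)\mapsto\Tr(XJYJ)$. If $X(y)=\ell(y)\,\eta$ has rank one, then $\Tr(XJXJ)=|\ell(J\eta)|^2$. Therefore
\begin{equation}\label{eq:positive}
\int_C\Tr(\alpha_P\wedge J\alpha_PJ)=\int_C|\Phi^P|^2\,dz\wedge d\bar z,\qquad \Phi^P=\sum_i\eta_i\,\overline{PJy_i}.
\end{equation}
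The derivatives $\partial^k\Phi^P$ for $k<K$ determine all the $PJy_i$. These in turn determine $P$, because the $Jy_i$ have invertible Wronskian matrix. By \eqref{eq:cond} and \eqref{eq:interp} we get
\begin{equation}\label{eq:lower}
\|J\|\,|P|\lesssim\|\Phi^P\|_{L^2}.
\end{equation}

Now take $P=L_u-L_{u'}$. For $y\in V_{u'}$, \eqref{eq:lagrange} gives $(Py)\eta_i=\partial[y,\eta_i]$. So $\alpha_P$ is the differential of the equivariant function $y\mapsto\sum_i[y,\eta_i]\,y_i$. By Stokes' theorem the left side of \eqref{eq:positive} vanishes, and then \eqref{eq:lower} gives $P=0$. Thus $u'=u$.

\subsection{The split form}

By Schur's lemma $J^2$ is now a scalar, which is real because it commutes with $J$. We normalize so that $J^2=\varepsilon=\pm1$. Then \eqref{eq:cond} says that $\|J\|\lesssim1$.

If $K$ is odd, taking determinants gives $\varepsilon=1$. If $K=2m$, consider
\begin{equation}
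D=\det\big(\eta,\dots,\eta^{(m-1)},J\eta,\dots,J\eta^{(m-1)}\big),
\end{equation}
a section of $|\omega|^{-m^2}$. Suppose $D$ vanished identically. By analyticity it would still vanish with the last $m$ columns frozen at one point. The curve $\eta(z)$ spans the quotient of $V_u$ by those columns, so its Wronskian in that quotient is not identically zero. This is a contradiction.

Where $D\ne0$, write $\eta^{(m)}=\sum_{i<m}(a_i\eta^{(i)}+c_iJ\eta^{(i)})$. Applying $J$ to this equation and differentiating the determinant, we find
\begin{equation}
\partial D=a_{m-1}D,\qquad\bar\partial D=\bar a_{m-1}D,\qquad\partial\bar\partial D=\big(|a_{m-1}|^2-\varepsilon|c_{m-1}|^2\big)D.
\end{equation}
So $\partial\bar\partial\log|D|=-\varepsilon|c_{m-1}|^2$. At a maximum of $|D|\varrho^{m^2}$ this must be negative. Hence $\varepsilon=1$, and $\rho_u$ preserves the real form of $V_u$ fixed by $J$.

\subsection{Transversality}\label{ssec:trans}

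Let $u$ be real. By variation of constants, the derivative of $\rho_u$ in the direction $P$ is, up to a universal sign, the class $[\alpha_P]\in H^1(C,\End V_u)$. The tangent vectors to the conjugate variety are therefore the classes $[J\alpha_QJ]$.

We measure a cohomology class by the smallest norm of a representing cocycle, evaluated on the generators. Then $\|[\alpha_P]\|\lesssim|P|$. The cup product has norm $\lesssim1$, since its coefficients are fixed polynomials in the entries of the $\rho_u(\gamma)^{\pm1}$.

Take the cup product of $[\alpha_P]-[J\alpha_QJ]$ with $[J\alpha_PJ]$. The second term contributes nothing, being a product of two forms of type $(0,1)$. The first is given by \eqref{eq:positive}, and bounded below by \eqref{eq:lower}. The cup product with $[\alpha_Q]$ is treated in the same way. Together they give
\begin{equation}\label{eq:trans}
|P|+|Q|\lesssim\big\|[\alpha_P]-[J\alpha_QJ]\big\|.
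\end{equation}
The two tangent spaces thus have complex dimension $d/2$ and meet only in zero. This completes the proof of (A).

\subsection{Equations for real opers}\label{ssec:equations}

For the counting problem we need to express \eqref{eq:trans} in terms of global equations. Consider the linear map on $K\times K$ matrices
\begin{equation}
\delta(u,u'):\ T\mapsto\big(T\rho_u(\gamma)-\overline{\rho_{u'}(\gamma)}\,T\big)_\gamma,
\end{equation}
and let $f(u,u')$ be the vector of its maximal minors. Then $f$ is entire on $\cB\times\bar\cB\simeq\C^d$, and $|f|\lesssim1$. An element $T$ of the kernel is the same thing as an antilinear intertwiner $Jv=\overline{Tv}$. So the zeroes of $f$ are exactly the points $(u,u)$ with $u$ real. We will show that \ti{at each zero, for every tangent vector $w$,}
\begin{equation}\label{eq:df}
|w|\lesssim|df(w)|.
\end{equation}

First we need a quantitative Schur lemma. Suppose $X\in\End V_u$ has $\|[X,\rho_u(\gamma)]\|\le\eps$ for all the generators. We claim that the distance from $X$ to the scalars is $\lesssim\eps$.

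On the universal cover there is a unique holomorphic differential operator $D_X$ of order less than $K$, from $\omega^{(1-K)/2}$ to itself, which acts on $V_u$ by $X$. The map $X\mapsto D_X$ is linear and equivariant, and on any fixed compact disc $\|X\|\lesssim\sup|D_X|\lesssim\|X\|$. Patch the translates of $D_X$ with a fixed partition of unity. This gives a smooth section $D'$ of the bundle of such operators over $C$, with $|D'-D_X|\lesssim\eps$ on a fundamental domain and $|\bar\partial D'|\lesssim\eps$. That bundle does not depend on $u$. Its graded pieces are the $\omega^{-i}$ for $0\le i<K$, so its only holomorphic sections are the constants. By ellipticity $D'$ is within $\lesssim\eps$ of a constant, which proves the claim.

Now let $T_0$ be a unit vector in the kernel of $\delta$. By \eqref{eq:cond}, $\|T_0^{-1}\|\lesssim1$. Since $\delta(T_0X)=(T_0[X,\rho_u(\gamma)])_\gamma$, the claim says that the other $K^2-1$ singular values of $\delta$ are $\gtrsim1$.

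The number $|df(w)|$ is the product of these singular values with the distance from $(\partial_w\delta)T_0$ to the image of $\delta$. Let $w=(P,\bar Q)$, and multiply each component by $T_0^{-1}$ on the left and $\rho_u(\gamma)^{-1}$ on the right. This takes the image of $\delta$ to the coboundaries, and $(\partial_w\delta)T_0$ to a cocycle representing $\pm([\alpha_P]-[J\alpha_QJ])$. So \eqref{eq:df} follows from \eqref{eq:trans}.

\section{WKB estimates}\label{sec:wkb}

In this section we show that complex conjugation does not change the limiting spectral curve of a semiclassical family, however singular that curve is. We then deduce (E).

\subsection{Block diagonalization}\label{ssec:block}

We begin with a form of Sibuya's splitting theorem \cite{Wa}. We include the proof because we need it for sequences.

Consider \eqref{eq:system} near $z=0$, and suppose $A_n=D_n+E_n$, with $D_n\to A$ block diagonal and $E_n\to0$. Suppose also that each block of $A(0)$ has a single eigenvalue, and that these eigenvalues are distinct. \ti{Then on a fixed neighborhood of $0$ there are holomorphic gauge transformations $1+O(\|E_n\|)$ which make the system block diagonal, with coefficient $D_n+O(\|E_n\|)$.}

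We look for a transformation $1+X$ with $X$ off-diagonal. Using subscripts $\mathrm d$ and $\mathrm o$ for the block diagonal and off-diagonal parts, the new coefficient is $D_n+(E_n(1+X))_{\mathrm d}$, provided that
\begin{equation}\label{eq:riccati}
\hbar_n\partial X-[A(0),X]=[D_n-A(0),X]+(E_n(1+X))_{\mathrm o}-X(E_n(1+X))_{\mathrm d}.
\end{equation}
The eigenvalues $\mu$ of $\mathrm{ad}\,A(0)$ on off-diagonal matrices are nonzero. Choose a square centered at $0$ such that no $\re(\mu z)$ is constant on a side, and let $z_\mu$ be the vertex where $\re(\mu z)$ is largest. Integrating along straight segments, the operator
\begin{equation}
h\mapsto\hbar^{-1}\int_{z_\mu}^ze^{\mu(z-z')/\hbar}h(z')\,dz'
\end{equation}
is a right inverse of $\hbar\partial-\mu$ on bounded holomorphic functions. Along these segments $\re\mu(z-z')\le-c|z-z'|$, so its norm is bounded independently of $\hbar$ and of the size of the square. By triangularizing $\mathrm{ad}\,A(0)$ we get such a right inverse for the left side of \eqref{eq:riccati}. If the square is small and $n$ is large, the contraction principle gives a solution $X=O(\|E_n\|)$.

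The hypothesis can be arranged near any point, for any semiclassical family. We first apply a holomorphic gauge transformation which block diagonalizes the limiting Higgs field; its derivative contributes only $O(\hbar_n)$.

\subsection{Conjugate families}\label{ssec:same}

Suppose given two semiclassical families, with the same $\hbar_n$ and the same limiting curve $C$. We will show: \ti{if their monodromies are complex conjugate for every $n$, then the limiting Higgs fields have the same characteristic polynomial.} The argument is modeled on the uniqueness of harmonic maps, in the spirit of \cite{KNPS}.

Let $\lambda_j$ and $\lambda'_i$ be the eigenvalues of the two Higgs fields, listed with multiplicity. Outside a finite subset of $C$ the multiplicities are locally constant. On a small disc there, put $h_j=\re\int\lambda_j$ and $h'_i=\re\int\lambda'_i$.

By \S\ref{ssec:block} each system splits into blocks, whose coefficients converge to a scalar plus a nilpotent matrix. Near any point, the nilpotent part can be made as small as we like by choosing a suitable constant norm. So Gronwall's inequality shows that the first system has a fundamental matrix
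\begin{equation}
Y_n\cdot\mathrm{diag}(e^{h_j/\hbar_n}),\qquad\|Y_n^{\pm1}\|\le e^{o(1/\hbar_n)},
\end{equation}
and similarly for the second.

Let $J_n$ be the flat antilinear isomorphism between the two bundles. We measure it with Hermitian metrics which converge in the given frames. Up to factors $e^{o(1/\hbar_n)}$, its singular values at $z$ are those of a matrix
\begin{equation}\label{eq:tropmatrix}
\big(c_{ij,n}\,e^{(h'_i(z)-h_j(z))/\hbar_n}\big)_{ij},
\end{equation}
where the $c_{ij,n}$ are constants. Each minor of this matrix is a constant times the exponential of a harmonic function.

Consider the functions $\hbar_n\log\|\wedge^pJ_n\|$ on $C$, shifted to have maximum zero. By \eqref{eq:system} they are uniformly Lipschitz. By \eqref{eq:tropmatrix} any limit is subharmonic off a finite set. Being continuous, it is subharmonic everywhere, hence constant. It follows that for each singular value $s$ of \eqref{eq:tropmatrix}, the oscillation of $\hbar_n\log s$ on the disc tends to zero.

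Now take $p=1$ and pass to a subsequence. The limit is a constant, written as the maximum of finitely many harmonic functions $h'_i-h_j+\mathrm{const}$. One of these functions must itself equal that constant. For this pair $(i,j)$ we get $\lambda'_i=\lambda_j$. Moreover the $(i,j)$ entry is the largest entry throughout the disc, up to $e^{o(1/\hbar_n)}$.

Use this entry to clear its row and column. The singular values change by factors $e^{o(1/\hbar_n)}$, and the remaining matrix again has the form \eqref{eq:tropmatrix}, with row $i$ and column $j$ deleted. Repeating the argument matches all the $\lambda'_i$ with the $\lambda_j$, as desired.

\subsection{Discreteness}\label{ssec:discrete}

Let $G$ be semisimple. The opers for $G$ form finitely many copies of the space of opers for the adjoint group, so to prove (E) we may assume $G$ is adjoint.

In projective coordinates a $G$-oper has a unique canonical form $\partial-(e_-+\sum\varphi_ie_i)$ \cite{BD}. Here $e_-$ is the lowering operator of a principal $\mathfrak{sl}_2$, the $e_i$ are highest weight vectors, and $u=(\varphi_i)$ is a point of the Hitchin base of $G$. Define $F$ and $\|u\|$ by \eqref{eq:F}. Suppose $u_n\to u$ and $R_n\to\infty$. After conjugation by the Weyl cocharacter evaluated at $R_n^{-1}$, the opers $R_n\cdot u_n$ give a semiclassical family in every representation of $G$. The limiting Higgs field is $e_-+\sum\varphi_ie_i$.

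Suppose that $R_n\cdot u_n$ and $R_n\cdot u'_n$ have complex conjugate monodromies, with $u'_n\to u'$. Every representation of $G$ is real for the split form. So by \S\ref{ssec:same} the two limiting Higgs fields have the same characteristic polynomial in every representation. All invariant polynomials then agree on them, and Kostant's slice theorem gives $u=u'$.

It follows that there is a constant $c_0$ such that
\begin{equation}\label{eq:sector}
\re F(u,u')+c_0\ \ge\ 1+\tfrac14\big(\|u\|^{2N}+\|u'\|^{2N}\big)\qquad\text{whenever }\rho_u\simeq\bar\rho_{u'}.
\end{equation}
Indeed, counterexamples with $c_0\to\infty$ would be unbounded. After rescaling, a subsequence would converge to a pair $(u,u)$ with $\|u\|=1$, and we would get $1\le\frac12$.

The pairs with $\rho_u\simeq\bar\rho_{u'}$ form a closed analytic subset of $\cB\times\bar\cB$, since oper monodromies are irreducible \cite{BD} and so are separated by invariant functions. By \eqref{eq:sector}, $\re F$ attains a minimum on each irreducible component of this set, so it is constant there. The component is then compact, hence a point. This proves (E).

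\section{Varying the complex structure}\label{sec:teich}

We return to $SL(K)$ and prove (B).

Over a small coordinate ball $U$ in Teichm\"uller space $\cT$, choose a holomorphic family of projective structures and holomorphic frames for the spaces $H^0(\omega^j)$. The opers are then parametrized by $(t,u)\in U\times\cB$, and their monodromy $\rho_{t,u}$ is holomorphic. Consider the equation
\begin{equation}\label{eq:twostructures}
\rho_{t,u}\simeq\overline{\rho_{t',u'}}.
\end{equation}
Locally it amounts to $d$ holomorphic equations in $(t,u,\bar t',\bar u')$.

When $t=t'$, (A) says that its solutions are the real opers. By transversality and the implicit function theorem, near such a solution $(u,\bar u')$ is a holomorphic function of $(t,\bar t')$. Thus the real opers form a closed subset of the bundle of opers, which maps to $\cT$ by a local diffeomorphism. It remains to show that they cannot escape to infinity along a path in $\cT$.

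In \S\ref{ssec:same} the two families were allowed to have different complex structures with the same limit. So after shrinking $U$, the proof of \eqref{eq:sector} applies to all solutions of \eqref{eq:twostructures}. On this set of solutions the function
\begin{equation}
H=\log(F+c_0)
\end{equation}
is holomorphic, with $|\im H|<\pi/2$ and $\re H\ge0$. Also $\re H\to\infty$ as $\|u\|+\|u'\|\to\infty$.

Fix $t_1\in U$ and a unit vector $v$, and let $r$ be less than the distance from $t_1$ to $\partial U$. Restrict \eqref{eq:twostructures} to
\begin{equation}
t=t_1+\tau v,\qquad t'=t_1+\bar\tau v,\qquad|\tau|\le r.
\end{equation}
This defines an analytic set in the variables $(\tau,u,\bar u')$, all of whose components have positive dimension. When $\tau$ is real we have $u=u'$ by (A), so $\im H=0$.

On the upper half disc let $\vartheta(\tau)=\arg\frac{r+\tau}{r-\tau}$. This harmonic function is $\pi/2$ on the open arc, and we set it to $0$ on the closed diameter. For $\eps>0$ consider, on the part of our analytic set over the closed half disc, the upper semicontinuous function
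\begin{equation}
\pm\im H-\vartheta(\tau)-\eps\re H.
\end{equation}
It is nonpositive over the boundary, and tends to $-\infty$ at infinity. Suppose it had a positive maximum. The maximum would be attained on a compact set lying over the interior. By the maximum principle that set would contain an irreducible component, which is impossible in positive dimension.

Letting $\eps\to0$ we get $|\im H|\le\vartheta(\tau)$. Apply this to the local branch through any real oper over $t_1$. Since $\vartheta(\tau)\sim2\im\tau/r$, we obtain
\begin{equation}
\Big|\frac{dH}{d\tau}(0)\Big|\le\frac2r.
\end{equation}

So the derivative of $\log(\|u\|^{2N}+c_0)$ along the real opers is bounded, locally uniformly in $t$, by the same constant on all branches. A partial lift of a smooth compact path in $\cT$ is therefore bounded. It has a limit point, which is a real oper, and so the lift extends. A local diffeomorphism along which all such paths lift is a covering. This proves (B).

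\section{Abelianizing complex conjugation}\label{sec:conj}

From now on $C$ is fixed again. We have seen that complex conjugation preserves the limiting spectral curve. In this section we find out what it does to the spectral line bundle.

\subsection{The statement}\label{ssec:statement}

Let $\Hod\to\C$ be the moduli space of $\hbar$-connections for $SL(K)$ \cite{Si}. Its fiber over $\hbar\ne0$ is biholomorphic to $\cM$, and its fiber over $0$ is the moduli space of Higgs bundles. It is Hausdorff, and it is smooth over $\C$ near any stable Higgs bundle. On the stable locus its topology is that of convergence modulo gauge, so a semiclassical family with stable limit converges in $\Hod$.

For $u\in\cB^\circ$, the Higgs bundles with spectral curve $\Sigma=\Sigma_u$ are stable. They correspond to the line bundles on $\Sigma$ in a torsor over the Prym variety \cite{BNR}. Let $\cL_0$ be the one given by the Hitchin section.

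If $c\in\Lambda_\R$ is represented by a \v Cech cocycle $c_{ab}$, let $\cL(c)$ be the line bundle with transition functions $e^{2ic_{ab}}$. This identifies $\Lambda_\R/\pi\Lambda$ with the Prym variety. Our convention is that a closed form with local primitives $S_a$ has cocycle $S_a-S_b$.

Now suppose that $u_n\to u\in\cB^\circ$, that $R_n=1/\hbar_n\to\infty$, and that
\begin{equation}
R_n\im[\lambda_{u_n}]\to c\quad\text{in }\Lambda_\R/\pi\Lambda.
\end{equation}
We will show: \ti{the $\hbar_n$-connections with monodromy $\bar\rho_{R_n\cdot u_n}$ converge in $\Hod$ to the Higgs bundle given by $\cL_0\otimes\cL(c)$ on $\Sigma_u$.}

Since the limit is prescribed, we may pass to subsequences freely. We mostly drop the index $n$.

\subsection{Standard solutions}

Over a small disc $U\subset C$, choose convergent primitives $S$ of $\lambda$ on the curves $\Sigma_{u_n}$. Let $x\in\Sigma$ be an unramified point over $U$. Suppose $\psi$ is a sequence of solutions \eqref{eq:jet} such that $e^{-S/\hbar}\psi$ converges uniformly near $x$.

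Write $y=e^{S/\hbar}a$ and substitute in \eqref{eq:oper}. The leading term vanishes exactly. Since $c_{j1}=(K-j)/2$, the next term gives in the limit
\begin{equation}
\chi_\lambda\,\partial a+\tfrac12\big(\chi_{\lambda\lambda}\,\partial\lambda+\chi_{\lambda z}\big)a=0,
\end{equation}
where subscripts denote partial derivatives of $\chi=\chi_u$. So $\chi_\lambda a^2$ is constant, and the limit of $e^{-S/\hbar}\psi$ is a constant multiple of
\begin{equation}\label{eq:standard}
\chi_\lambda^{-1/2}\,(1,\lambda,\dots,\lambda^{K-1}).
\end{equation}
This vector is well defined up to sign, independently of the coordinate. We call $\psi$ \ti{standard at $x$} if the constant is $\pm1$.

\subsection{Local real structures}\label{ssec:local}

We claim that every point of $C$ has a neighborhood $U$ with the following property. \ti{The solution spaces over $U$ carry antilinear involutions $\sigma$ such that, for each unramified $x$ over $U$, some sequence of $\sigma$-fixed solutions is standard at $x$.}

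First block diagonalize the companion matrix of $\chi_{u_n}$, and then apply \S\ref{ssec:block} with $E_n=O(\hbar)$. The blocks have size $1$, except for one block of size $2$ if we are at a branch point. We construct $\sigma$ block by block.

A block of size $1$ has coefficient $\lambda+O(\hbar)$. So it has a solution equal to $e^{S/\hbar}$ times a holomorphic function bounded away from $0$ and $\infty$. After passing to a subsequence and rescaling, this solution is standard. We let $\sigma$ fix it.

The block of size $2$ converges at the branch point to a scalar plus a nonzero nilpotent, because companion matrices are regular. So we may assume its upper right entry $b$ is nowhere zero. Remove the trace by a scalar exponential, and let $w$ be $b^{-1/2}$ times the first component. The pair $(w,\hbar\partial w)$ is related to the two components by a matrix with invertible limit, and
\begin{equation}\label{eq:schrodinger}
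\hbar^2\partial^2w=Qw,\qquad Q=\tfrac14(\lambda_+-\lambda_-)^2+O(\hbar).
\end{equation}
Here $\lambda_\pm$ are the two colliding sheets of $\Sigma_{u_n}$, so $Q$ has one simple zero.

Let $\xi=\int\sqrt Q\,dz$, integrated from that zero. It is a function on the double cover, where $\arg\xi$ runs over $\R/6\pi\Z$, and exchanging the sheets adds $3\pi$ to $\arg\xi$. Away from the zero, $2\xi$ is the integral along a loop avoiding the zero. So the $O(\hbar)$ term in \eqref{eq:schrodinger} changes $\xi$ by $O(\hbar)$ there.

For $k=0,1,2$ consider the sector $|\arg\xi-2\pi k|<3\pi/2$. These three sectors cover the punctured double cover. Fix a basepoint on the central ray of each. Any point of the sector with smaller $|\xi|$ can be reached from the basepoint by a path which avoids $\xi=0$ and along which $\re\xi$ does not increase. (Go radially, then along a circle, and then vertically if necessary.) The Liouville-Green theorem with error bounds \cite[Ch.~6, \S11]{Ol} therefore gives solutions
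\begin{equation}
w_k=Q^{-1/4}e^{-\xi/\hbar}\,(1+O(\hbar)),
\end{equation}
with the estimate locally uniform on the $k$-th sector and uniform in $n$.

Let $\psi_k$ be the corresponding solutions of the original system. After a common rescaling and passage to a subsequence, $e^{-S/\hbar}\psi_k$ converges on the $k$-th sector to a nonzero multiple of \eqref{eq:standard}.

The central ray of each sector lies opposite to a ray contained in both of the other sectors. Evaluating there, we see that $\hbar$ times the Wronskian of any two of the $w_k$ has a nonzero limit. So after multiplying the $\psi_k$ by constants with nonzero limits, we may assume
\begin{equation}\label{eq:threeterm}
\psi_0+\psi_1+\psi_2=0.
\end{equation}
On the ray $\arg\xi=\pi$, which lies in sectors $0$ and $1$, the term $\psi_2$ is exponentially smaller than the other two. Hence the multiples of \eqref{eq:standard} attached to $\psi_0$ and $\psi_1$ agree up to sign. The same holds for the other pairs. After dividing by a common constant, each $\psi_k$ is standard throughout its sector.

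The relation \eqref{eq:threeterm} has real coefficients. So there is an antilinear involution of the block which fixes all three $\psi_k$. This proves the claim.

\subsection{Gluing}

Cover $C$ by finitely many discs $U_a$ as in \S\ref{ssec:local}, with no branch point in the closure of an overlap. Each $\sigma_a$ is a linear isomorphism, over $U_a$, from the conjugate local system to the original one. So the conjugate $\hbar$-connection is obtained by cutting the oper into the pieces over the $U_a$, and regluing with the flat automorphisms $\sigma_a\sigma_b^{-1}$. We have to find the limit of these automorphisms.

Near a point of $U_a\cap U_b$, choose a standard $\sigma_a$-fixed solution for each sheet. These are the columns of a fundamental matrix $\Psi_a=Y_a\,e^{S_a/\hbar}$, where $S_a$ is now regarded as a diagonal matrix. Do the same for $b$. After adjusting signs, $Y_a$ and $Y_b$ converge to the same invertible matrix, with columns \eqref{eq:standard}.

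Write $\Psi_b=\Psi_aT$, with $T$ constant. Then
\begin{equation}\label{eq:T}
e^{S_a/\hbar}\,T\,e^{-S_b/\hbar}=Y_a^{-1}Y_b\to1.
\end{equation}
The automorphism $\sigma_a\sigma_b^{-1}$ takes $\Psi_b$ to $\Psi_a\bar T$, so its matrix is
\begin{equation}
Y_a\,\big(e^{S_a/\hbar}\,\bar T\,e^{-S_b/\hbar}\big)\,Y_b^{-1}.
\end{equation}
Replacing $T$ by $\bar T$ does not change the absolute value of any entry of \eqref{eq:T}. So the off-diagonal entries of the middle factor still tend to zero. Its diagonal entries are
\begin{equation}
e^{2i\im(S_a-S_b)/\hbar}\,(1+o(1)).
\end{equation}

Along a subsequence these phases converge to transition functions for $\cL(c)$. Thus the reglued connections form a semiclassical family. Its limit is obtained from the Hitchin section by multiplying the gluing maps of the eigenlines by those transition functions. This is the statement of \S\ref{ssec:statement}.

\section{Counting real opers}\label{sec:count}

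\subsection{The quantization condition}

We now prove (C). By compactness it is enough to consider sequences $R_n\cdot u_n$ with $R_n\to\infty$ and $u_n\to u\in\cB^\circ$. Parametrize the nearby points as
\begin{equation}\label{eq:zoom}
R_n\cdot(u_n+v/R_n),\qquad v\in\cB.
\end{equation}
For bounded $v$, the class $\im[\lambda]$ at this point is
\begin{equation}\label{eq:zoomperiod}
R_n\im[\lambda_{u_n}]+\im[\dot\lambda_v]+o(1),
\end{equation}
where $\dot\lambda_v$ is given by \eqref{eq:lambdadot} at $u$. In the coordinate $v$ the special K\"ahler metric converges to a flat one. The condition $\im[\dot\lambda_v]\in\pi\Lambda$ defines a lattice, whose minimal length is bounded below on $\mathcal C$. We take $\eps$ smaller than a third of this bound.

Suppose first that the points $R_n\cdot u_n$ are real. Then each conjugate connection is isomorphic to the oper itself, and the opers converge to $\cL_0$. By \S\ref{ssec:statement}, every limit point of $R_n\im[\lambda_{u_n}]$ in $\Lambda_\R/\pi\Lambda$ is zero. Hence the distance from $R_n\cdot u_n$ to the nearest integral Strebel point tends to zero. By our choice of $\eps$, for large $n$ no other such point is within $\eps$.

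Conversely, suppose the $R_n\cdot u_n$ are integral Strebel points. The systems \eqref{eq:jet} define a holomorphic map $\cB\times\C\to\Hod$ over $\C$, which at $\hbar=0$ is the Hitchin section. Near $(u,0)$ this map is therefore an embedding, of codimension $d/2$. Let $\theta$ be a local holomorphic submersion to $\C^{d/2}$ which cuts out its image. The Hitchin section is transverse to the Hitchin fibers, so $\theta$ restricts to a local coordinate system on the fiber over $u$.

Let $\theta_n(v)$ be the value of $\theta$ on the $\hbar_n$-connection conjugate to the oper \eqref{eq:zoom}. We can apply \S\ref{ssec:statement} along any convergent sequence of values of $v$. By \eqref{eq:zoomperiod}, on a small fixed ball the maps $\theta_n$ are defined for large $n$ and converge uniformly to
\begin{equation}
v\mapsto\theta\big(\cL_0\otimes\cL(\im[\dot\lambda_v])\big).
\end{equation}
This limit has a nondegenerate zero at $v=0$. The $\theta_n$ are antiholomorphic, so by Rouch\'e's theorem each has exactly one zero $v_n$ near $0$, and $v_n\to0$.

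At $v_n$ the conjugate connection is an oper, so by (A) the point \eqref{eq:zoom} is real. Any other sequence of real opers within distance $\eps$ also has $v\to0$, by the first half of the proof. It consists of zeroes of $\theta_n$, so it eventually agrees with $v_n$. This proves (C).

\subsection{Near the discriminant}\label{ssec:disc}

Let $\nu_R=R^{-d}\sum_{u\ \mathrm{real}}\delta_{R^{-1}\cdot u}$. We will show: \ti{for any compact $Z\subset\cB\setminus\cB^\circ$ and any $\eps>0$, there is an open set $O\supset Z$ with $\limsup_{R\to\infty}\nu_R(O)\le\eps$.} The idea is to replace the equations of \S\ref{ssec:equations} by polynomials and apply B\'ezout's theorem.

Put $f_R(u,u')=f(R\cdot u,R\cdot u')$. Consider a holomorphic coordinate system $(w_1,\dots,w_d)$ on an open subset of $\cB\times\bar\cB$, whose range contains the closed unit polydisc. For $r<1/4$ we count the zeroes of $f_R$ in the thin region
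\begin{equation}
W_r=\{|w_1|<r,\ |w_2|,\dots,|w_d|<1/2\}.
\end{equation}

By \eqref{eq:df} and the Cauchy-Binet formula, at each zero we can choose $d$ components of $f_R$ whose Jacobian matrix has inverse bounded by $e^{cR}$. Here $c$ depends on the chart, but not on $r$ or $R$. The number of possible choices is fixed, so we consider one choice $\tilde f$ and the zeroes for which it works. Enlarging $c$, we may assume that $\tilde f$ and its first two derivatives are bounded by $e^{cR}$ on the unit polydisc.

For large $R$, Taylor's formula shows that the balls of radius $e^{-3cR}$ about these zeroes are disjoint, and that $|\tilde f|\ge\frac12e^{-4cR}$ on their boundaries.

Truncate the power series of $\tilde f$ to degree $n_1$ in $w_1$ and degree $n$ in each of the other variables. On the balls the error is at most a fixed constant times
\begin{equation}
e^{cR}\big((2r)^{n_1}+(3/4)^n\big).
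\end{equation}
We can make this smaller than $\frac12e^{-4cR}$ by taking $n=\lceil AR\rceil$ and $n_1=\lceil AR/|\log2r|\rceil$, with $A$ depending only on $c$. By Rouch\'e's theorem the truncated system has an isolated zero in each ball. By B\'ezout's theorem on $(\mathbb P^1)^d$ it has at most $d!\,n_1n^{d-1}$ isolated zeroes. Hence
\begin{equation}\label{eq:thin}
\limsup_{R\to\infty}\ R^{-d}\,\#\{\text{zeroes of }f_R\text{ in }W_r\}\le\frac{c'}{|\log2r|},
\end{equation}
with $c'$ depending only on the chart.

Now let $\Delta$ be a nonzero polynomial vanishing on $\cB\setminus\cB^\circ$. At each zero of $\Delta$, some derivative $\partial^\alpha\Delta$ vanishes and has nonzero differential. So there are countably many charts as above, each with $w_1$ a multiple of some $\partial^\alpha\Delta(u)$, such that the sets $\{w_1=0,\ |w_i|<1/2\}$ cover the points $(u,u)$ with $u\in Z$. In the $k$-th chart choose $r$ so that the right side of \eqref{eq:thin} is less than $2^{-k}\eps$. Finitely many of the resulting regions cover $Z$, and their union gives the required $O$.

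\subsection{The Weyl law}

In the affine coordinates of \S\ref{ssec:strebel}, the rescaled integral Strebel points form the lattice $R^{-1}\Lambda$. So (C) gives \eqref{eq:weyl} whenever $\phi$ is supported in $\cB^\circ$.

In particular the sets $O$ of \S\ref{ssec:disc} have $\nu(O)\le\eps$, so $\nu$ is locally finite on $\cB$. A general $\phi$ can be split into one part supported in $\cB^\circ$ and one supported in such an $O$. Letting $\eps\to0$ proves (D).

\section{Some consequences}\label{sec:cons}

\subsection{The spectrum of the Hitchin system}

By (D), the number of real opers with $\|u\|\le R$ is asymptotic to
\begin{equation}
\nu(\{\|u\|\le1\})\;R^{(K^2-1)(2g-2)}.
\end{equation}
This is the count which the analytic Langlands correspondence predicts. The relevant phase space is a component of the moduli space of $PGL(K)$-Higgs bundles. Its smooth Hitchin fibers are dual Prym varieties, with first homology $\Lambda^*$. With the real symplectic form normalized so that the action variables are $2\im\oint\lambda$, the Bohr-Sommerfeld rule is \eqref{eq:strebel}, and $\nu$ is the pushforward of the Liouville measure divided by $(2\pi)^d$. So there is asymptotically one real oper per Planck cell. We have not shown that these opers are eigenvalues of operators on a Hilbert space, which is a separate conjecture \cite{EFK1,EFK2}.

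It also follows that no nonzero polynomial in $u$ and $\bar u$ vanishes on all real opers, since its part of highest weight would vanish on the support of $\nu$. Moreover, for $K>2$ the real opers coming from $SL(2)$, or from a symplectic or orthogonal group, have density zero, because they satisfy $\varphi_3=0$.

\subsection{Labels}

Since $\cT$ is contractible, (B) says that the set of real opers depends only on the underlying oriented surface. Changing the square root of $\omega$ twists the monodromy by signs, which does not affect reality, so the whole mapping class group acts on this set. For $K=2$ it is a set of multicurves \cite{Go}. For $K>2$, (C) and (D) label a subset of density one by integral Strebel points, and hence attach to its members the finite graphs of \S\ref{ssec:strebel}.

We have not found labels for the remaining real opers, which lie near the discriminant. It is natural to guess that the full set is the set of integral higher laminations, which should also label the line defects of the theory $S[A_{K-1},C]$. We also expect (A)--(D) to have analogues for every semisimple group, but in that generality we have proved only (E).

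\end{document}
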